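# Sierksma's Conjecture Fails for Three Parts

Claude

*Autonomous unpublished manuscript*

## Summary

By Tverberg's theorem, any $(d+1)(q-1)+1$ points in $\mathbb R^d$ can be split into $q$ parts whose convex hulls meet. In 1979 Sierksma conjectured that this can always be done in at least $((q-1)!)^d$ ways. Schöneborn showed that the version for continuous maps is equivalent to the same bound for winding partitions.

We disprove the conjecture, in its original form for point sets, for $q=3$. This is the smallest number of parts for which it is not trivial. The failure is exponential: there is a constant $c<2$ such that, for every large $d$, some $2d+3$ points in general position in $\mathbb R^d$ have at most $c^d$ Tverberg partitions.

Section 1 reviews the problem and states the theorem. Section 2 constructs a counterexample in four steps. The first two produce an equivariant map on the deleted join with few zeros, and the last two convert it into a point set. Section 3 derives the exponential bound and the consequence for winding partitions.

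## 1 Introduction

### 1.1 The Tverberg Theorem and Sierksma's conjecture

**Theorem 1.1** (Tverberg [T]). *Any $(d+1)(q-1)+1$ points in $\mathbb R^d$ can be partitioned into $q$ sets whose convex hulls have a common point.*

Such a partition, with its parts unordered, is a **Tverberg partition**. We allow points to coincide, in which case we partition their indices.

**Conjecture 1.2** (Sierksma [Si]). *There are always at least $((q-1)!)^d$ Tverberg partitions.*

Equality holds if $q-1$ points lie near each vertex of a simplex and the last point is its center. Many other configurations give equality as well [W, BLN]. For continuous maps, Schöneborn [Sch, Section 2.3] proved the bound equivalent to a statement about the $d$-skeleton, and to one about winding partitions of the $(d-1)$-skeleton. See also [SZ].

### 1.2 How few Tverberg partitions can there be?

The conjecture is easy for $q\le 2$ and for $d=1$. Hell [H2] proved it for $q=3$, $d=2$, and Soberón [So] gave an elementary proof of that case. For primes there is the following bound.

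**Theorem 1.3** (Vučić and Živaljević [VZ]). *If $q$ is prime, there are at least $\frac1{(q-1)!}(q/2)^{(d+1)(q-1)/2}$ Tverberg partitions.*

Hell [H1] extended this to prime powers, and further lower bounds appear in [BB, A]. A preprint of Sarkaria [Sa2] announced a proof of the conjecture by a signed count, but the later literature treats the problem as open [BS, BB, So].

Let $T(d)$ be the least number of Tverberg partitions into three parts of $2d+3$ points in $\mathbb R^d$. A small perturbation creates no new partitions, so the minimum is attained in general position. For $q=3$, Conjecture 1.2 says that $T(d)=2^d$.

**Theorem 1.4** (Main Theorem). *The limit $\gamma=\lim_{d\to\infty}T(d)^{1/d}$ exists, and $3/2\le\gamma<2$. In particular, Sierksma's conjecture is false for $q=3$ and all sufficiently large $d$.*

The inequality $\gamma\geq 3/2$ is Theorem 1.3. We have not estimated the first dimension in which the conjecture fails.

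### 1.3 Test maps

Let $\omega=e^{2\pi i/3}$ and $Y=\{t\omega^j: t\ge0,\ j\in\mathbb Z_3\}\subset\mathbb C$. A nonzero point $t\omega^j$ has **label** $j$. The threefold deleted join of the simplex with $n$ vertices is
$$J_n=\Big\{\xi\in Y^n:\sum|\xi_i|=1\Big\}.$$
It has one facet $\sigma_w$ for each word of labels $w\in\mathbb Z_3^n$. The symmetric group $\mathfrak S_3$ acts $\mathbb R$-linearly on $\mathbb C$ by permuting $1,\omega,\omega^2$, and it acts coordinatewise on tuples. Equivariance always refers to this action.

**Definition 1.5.** Let $n=2d+3$. A **test map of dimension $d$** is a continuous, positively homogeneous, equivariant map $F=(F_0,\dots,F_d):Y^n\to\mathbb C^{d+1}$ with $F_0(\xi)=\sum c_i\xi_i$, where all $c_i>0$. Its **zeros** are the points of $J_n$ at which it vanishes.

All zeros lie in the compact set
$$K=\{\xi\in J_n:F_0(\xi)=0\}.$$
Every $\xi\in K$ carries all three labels. Hence its stabilizer is trivial, and $\lambda\mapsto\lambda\xi:=\sum\lambda_i\xi_i$ maps $\mathbb R^n$ onto $\mathbb C$.

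The next lemma is Sarkaria's encoding of Tverberg partitions [Sa1].

**Lemma 1.6.** *Suppose a test map is given by a real matrix with columns $c_i(1,p_i)$, where $p_i\in\mathbb R^d$. Then the number of facets that contain a zero is six times the number of Tverberg partitions of $p_1,\dots,p_n$.*

*Proof.* A point $\xi\in\sigma_w$ is a zero exactly when the three real vectors $\sum_{w_i=j}c_i|\xi_i|(1,p_i)$, $j\in\mathbb Z_3$, are equal. Such a point exists exactly when the sets $\{p_i:w_i=j\}$ have intersecting convex hulls. ∎

## 2 The counterexample

This section proves the following statement.

**Theorem 2.1.** *For every $\varepsilon>0$ there is a $d$ with $T(d)<\varepsilon\,2^d$.*

**Remark 2.2.** The zeros of a test map represent an obstruction class, and Sierksma's configuration gives a representative that is a tensor power. Step 1 shortens the sixteenth power by one term without changing the class. Step 2 turns powers of this saving into a nonlinear test map with few zeros.

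To remove the nonlinearity we use a fixed system of three linear equations in six variables from $Y$. It has $2^3$ solutions, so adjoining it does not change the ratio to Sierksma's bound. However, the mean of its solutions is a nonlinear function $\psi$ of the right-hand side. Step 3 rebuilds the test map from $\psi$. Step 4 replaces each use of $\psi$ by an average over many copies of the system.

### 2.1 Step 1: A tensor with few terms

Let $V$ be the abelian group with generators $v_0,v_1,v_2$ and the relation $v_0+v_1+v_2=0$. Indices are read modulo 3. We write tensor products by juxtaposition, and powers are tensor powers.

A **term** is a tensor $\pm v_{w_1}\cdots v_{w_m}$. Let $\|\alpha\|$ be the least number of terms whose sum is $\alpha$. This number is subadditive and submultiplicative. The group $\mathfrak S_3$ acts diagonally on $V^{\otimes m}$. Let $g$ be the rotation $v_j\mapsto v_{j+1}$, and put $N=1+g+g^2$.

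Define
$$a_s=v_{s+1}v_{s+2},\qquad b_s=-v_{s+2}v_{s+1},\qquad I=v_1v_2-v_2v_1 .$$
Then $ga_s=a_{s+1}$ and $gb_s=b_{s+1}$. The relation in $V$ gives, for every $s$,
$$a_s+b_s=I,\qquad a_s-b_{s+1}=-v_{s+2}v_{s+2},\qquad a_s-b_{s+2}=-v_{s+1}v_{s+1}.\tag{1}$$
In particular $gI=I$, and $a_s-b_{s'}$ is a single term whenever $s\ne s'$.

**Proposition 2.3.** *There is a tensor $U\in V^{\otimes32}$ such that $U-I^{16}$ lies in the image of $N$ and $\|U\|\le2^{16}-1$.*

The proof makes exchanges that cost nothing until one term can be saved. Shortening a tensor decomposition in this way is familiar from work on matrix multiplication [KM]. We use the $g$-invariant tensor
$$u=III-a_0a_0a_0-a_1a_1a_1-a_2a_2a_2$$
and the five terms
$$x=b_0b_2a_2,\quad y=-a_1a_1a_1,\quad A=(b_0-a_2)a_2a_2,\quad A'=b_0a_0a_2,\quad B=b_0b_0a_2 .$$

**Lemma 2.4.** *We have $x+A=gy+A'+B$. Moreover,*
$$u=x+y+A+C=gx+y+C'=gx+gy+A'+C'',$$
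*where $\|C\|\le5$, $\|C'\|\le6$ and $\|C''\|\le5$.*

*Proof.* Both sides of the first identity equal $b_0Ia_2-a_2a_2a_2$. Since $gx=b_1b_0a_0$ and $gy=-a_2a_2a_2$, the identities $I=a_s+b_s$ give
$$\begin{aligned}
C&=III-a_0a_0a_0-b_0Ia_2\\&=a_0a_0b_0+a_0b_0I+b_0Ib_2,\\[2pt]
C'&=III-a_0a_0a_0-b_1b_0a_0-a_2a_2a_2\\&=(b_0a_0+a_1b_0)a_0+(b_2I+a_2b_2)b_0+a_2a_2(b_0-a_2),\\[2pt]
C''&=III-a_0a_0a_0-b_0a_0a_2-b_1b_0a_0-a_1a_1a_1\\&=a_0a_0b_0+b_0a_0b_2+b_1b_0b_0+a_1b_0b_1+a_1(b_0-a_1)a_1 .
\end{aligned}$$
The bounds follow from (1). ∎

*Proof of Proposition 2.3.* Put
$$(X_0,\dots,X_5)=(a_0,b_2,a_1,b_0,a_2,b_1).$$
By (1), $X_{m+1}+g^{-1}X_m=I$, and $X_m-X_{m+1}$ is a term. For $0\le m\le5$ set $\rho_m=2\cdot8^m$ and
$$t_m=X_m(gx)^m,\qquad L_m=\sum_{k=1}^m(g^{-1}X_{k-1})\,x^{k-1}\,y\,x^{m-k},$$
$$D_m=Iu^m-b_0x^m-t_m-L_m-gL_m .$$
We claim that
$$\|D_m\|\le\rho_m-m-2.\tag{2}$$
This holds for $m=0$, because $D_0=0$. Assume it for some $m\le4$. Write $t=t_m$, $L=L_m$ and $t'=X_{m+1}(gx)^m$, and put
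$$P=Iu^m-t-gL,\qquad P'=Iu^m-t'-gL,\qquad Q=Iu^m-t'-g^{-1}t .$$

Expand $u^m$ into $8^m$ terms using $u=gx+gy+A'+C''$. In $P$, and likewise in $P'$, exactly $m+1$ of these terms have their left factor $I$ replaced by a single term $I-X_k$. Hence
$$\|P\|,\ \|P'\|\le\rho_m-m-1.$$
Both $x$ and $gx$ occur in eight-term expansions of $u$, and
$$Q=X_{m+1}\big(u^m-(gx)^m\big)+(g^{-1}X_m)\big(u^m-x^m\big).$$
Hence $\|Q\|\le\rho_m-2$.

The key identity is
$$D_{m+1}=D_mx+PA+P'C+Qy+(gL)C'+tA'+t'C''+(t-t')B.\tag{3}$$
To verify it, substitute the definitions on the right and collect by left factors. By Lemma 2.4, the right factors are as follows.

| left factor | right factor |
|---|---|
| $Iu^m$ | $x+A+C+y=u$ |
| $gL$ | $-x-A-C+C'=-gx$ |
| $t$ | $-x-A+A'+B=-gy$ |
| $t'$ | $-C-y+C''-B=-gx$ |
| $b_0x^m+L$ | $-x$ |
| $g^{-1}t$ | $-y$ |

This proves (3), since $t_{m+1}=t'(gx)$, $L_{m+1}=Lx+(g^{-1}t)y$ and $gL_{m+1}=(gL)(gx)+t(gy)$. The difference $t-t'$ is a term, so (3) gives
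$$\|D_{m+1}\|\le(\rho_m-m-2)+6(\rho_m-m-1)+(\rho_m-2)+6m+1+5+1=8\rho_m-m-3 .$$
This completes the proof of (2).

Now $X_5=gb_0$, so $t_5=g(b_0x^5)$. The tensor $R=b_0x^5+L_5$ is a sum of six terms, and $Iu^5=R+gR+D_5$. Therefore
$$U:=Iu^5-NR=D_5-g^2R$$
satisfies $\|U\|\le(2^{16}-7)+6$.

The image of $N$ is preserved by tensoring with $g$-invariant tensors on either side. Since $u=I^3-N(a_0a_0a_0)$, it follows that $U-I^{16}$ lies in the image of $N$. ∎

### 2.2 Step 2: A continuous test map with few zeros

Call a zero of a test map **regular** if it is interior to a facet and, near it, the map agrees with a surjective $\mathbb R$-linear map from the span of that facet to $\mathbb C^{d+1}$.

**Proposition 2.5.** *For every $\varepsilon>0$ there is a test map of some dimension $d$ with fewer than $6\varepsilon\,2^d$ zeros, all of them regular.*

The proof changes an equivariant obstruction cocycle by coboundaries. This standard operation also underlies the work of Özaydin [Ö] and of Mabillard and Wagner [MW].

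*Proof.* Let $d=16k+1$ with $k$ large. Note that $d$ is odd. On $J_{2d+1}$, with coordinates $\xi_0,\dots,\xi_{2d}$, consider
$$f_0(\xi)=(\xi_0+\xi_{2j-1}+\xi_{2j})_{j=1}^d\in\mathbb C^d .$$
Orient every facet by the coordinates $|\xi_i|/|\xi_0|$, $1\le i\le 2d$. These orientations are preserved by $\mathfrak S_3$. The three facets containing a given ridge (a face of codimension one) induce the same orientation on it. A permutation $\pi$ multiplies the orientation of $\mathbb C^d$ by $\operatorname{sgn}\pi$.

Let $\mathcal C$ be the free abelian group on the words $[w]$ of length $2d+1$. A map from the $(2d-1)$-skeleton to $\mathbb C^d\setminus\{0\}$ has a **degree cochain** in $\mathcal C$, whose coefficient at $[w]$ is its degree on $\partial\sigma_w$. Let $\mathcal B$ be the kernel of the natural map $\mathcal C\to V^{\otimes(2d+1)}$. It is generated by the sums of the three facets around a ridge. Put $\Sigma=\sum_{\pi\in\mathfrak S_3}\operatorname{sgn}(\pi)\pi$.

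*The cochain of $f_0$.* The zeros of $f_0$ are the points with $\{\xi_{2j-1},\xi_{2j}\}=\{\omega\xi_0,\omega^2\xi_0\}$ for all $j$. At a zero the derivative is block diagonal. Its $j$th block has positive determinant exactly when $\xi_{2j}=\omega\xi_{2j-1}$. So the degree cochain of $f_0$ is
$$c_0=N\big([0]([12]-[21])^d\big)=\Sigma\big([012]([12]-[21])^{d-1}\big).$$

*A shorter cochain.* For $\alpha\in V^{\otimes(2d+1)}$, choose a lift $\tilde\alpha\in\mathcal C$, and let $\langle\alpha\rangle$ be the class of $\Sigma\tilde\alpha$ in $\mathcal C/\Sigma\mathcal B$. This is well defined and additive, and $\langle\pi\alpha\rangle=\operatorname{sgn}(\pi)\langle\alpha\rangle$. Hence, for every $\beta\in V^{\otimes 2d}$,
$$\langle v_0\,N\beta\rangle=\langle(Nv_0)\beta\rangle=0.\tag{4}$$

The transposition of the labels 1 and 2 sends $I$ to $-I$ and $a_1$ to $-b_2$. Thus $\langle v_0a_1I^{d-1}\rangle=\langle v_0b_2I^{d-1}\rangle$. Taking $\beta=a_0I^{d-1}$ in (4) and using $a_2+b_2=I$, we obtain
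$$\langle v_0a_0I^{d-1}\rangle=-\langle v_0I^d\rangle=-\langle v_0IU^k\rangle .$$
The second equality holds by (4), because $IU^k-I^d$ lies in the image of $N$. The left side is the class of $c_0$. So there is a cochain $c\in c_0+\Sigma\mathcal B$ with
$$\sum_w|c(w)|\le6\,\|IU^k\|\le6\cdot2^d(1-2^{-16})^k .$$

*Realizing it.* Let $\beta\in\mathcal B$ be the generator belonging to a ridge. If the ridge carries only one label, it is fixed by a transposition, and $\Sigma\beta=0$. Otherwise its stabilizer is trivial. We can then alter the map inside the ridge by a generator of $\pi_{2d-1}(\mathbb C^d\setminus\{0\})$, and equivariantly inside its translates. This adds $\pm\Sigma\beta$ to the degree cochain, with the sign at our disposal. After finitely many such changes the degree cochain is $c$.

The boundaries of the facets with only one label have not been touched. On these facets we keep $f_0$, which has no zero there. The remaining facets are permuted freely. On one facet $\sigma_w$ from each orbit, Hopf's degree theorem gives an extension with exactly $|c(w)|$ zeros that is affine and nonsingular near each of them. We place these zeros so that $-\sum\xi_i\notin Y$, which is possible because $w$ has at least two labels. Extending equivariantly and homogeneously gives a map $f:Y^{2d+1}\to\mathbb C^d$.

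Finally, define on $Y^{2d+3}$
$$F(\xi,z,z')=\Big(\sum\xi_i+z+z',\ f(\xi)\Big).$$
The equation $z+z'=\ell$ has only the trivial solution in $Y^2$ if $\ell=0$. If $\ell\notin Y$, it has exactly two solutions, and in both $z$ and $z'$ are nonzero with different labels. So $F$ has at most $12\cdot2^d(1-2^{-16})^k$ zeros, all regular. For large $k$ this is less than $6\varepsilon\,2^d$. ∎

### 2.3 Step 3: Reduction to networks

#### A linear system with a nonlinear mean

Let $(\alpha_1,\dots,\alpha_6)=(0,1,2,3,4,6)$. For $\ell\in\mathbb C$ consider the system
$$z_3+z_4=\ell,\qquad\sum_{i=1}^6z_i=0,\qquad\sum_{i=1}^6\alpha_iz_i=0,\qquad z\in Y^6.\tag{5}$$

**Lemma 2.6.** *There is a finite $\mathfrak S_3$-invariant set of rays, called **walls**, that cuts $\mathbb C$ into open convex **sectors** such that the following hold.*

1. *For $\ell=0$, the only solution of (5) is $z=0$.*
2. *On each sector, (5) has exactly eight solutions. They depend $\mathbb R$-linearly on $\ell$, and all their coordinates are nonzero.*
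3. *The mean of $z_2$ over the eight solutions extends to a continuous equivariant map $\psi:\mathbb C\to\mathbb C$ that is not $\mathbb R$-linear.*

*Proof.* Put $p_i=(1,\alpha_i)$. The last two equations say that the sum of the vectors $|z_i|p_i$ with a given label is the same vector $c$ for all three labels.

If $\ell=0$, then $z_3=z_4=0$. Four distinct points on a line do not contain three disjoint subsets with intersecting convex hulls. This proves part 1.

Call the indices 1, 2 *left* and the indices 5, 6 *right*. For these four indices put $\tau_j=(\alpha_3-\alpha_j)/(\alpha_4-\alpha_j)$, so that
$$(\tau_1,\tau_2,\tau_5,\tau_6)=(2/3,\ 1/2,\ 2,\ 4/3).$$
For $\ell\notin Y$, the first equation has two solutions $(z_3,z_4)$, which differ by an exchange. Fix one, say $z_3=s\omega^P$ and $z_4=t\omega^Q$ with $s,t>0$, and let $R$ be the third label. The walls are the rays of $Y$ and the rays on which $t/s$ or $s/t$ equals some $\tau_j$.

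Suppose $\ell$ lies on no wall. If only left indices had label $R$, the common barycenter would be at most $\alpha_2$. Then all three labels would need a left index, which is impossible. The same argument applies on the right. So $R$ occurs on both sides.

Comparing the labels $P$ and $Q$ shows that $sp_3-tp_4$ is a combination of the vectors $p_j$ of the remaining left and right indices. It is not a multiple of any single one of them, because $t/s\neq\tau_j$. Thus exactly one left index $j$ and one right index $i$ remain, and
$$sp_3-tp_4=\kappa_jp_j+\kappa_ip_i,\qquad \kappa_j,\kappa_i\neq 0 .$$
Each of these two indices has modulus $|\kappa|$. Its label is $Q$ if $\kappa>0$ and $P$ if $\kappa<0$. With $\kappa^\pm=\max(\pm\kappa,0)$, we have
$$c=sp_3+\kappa_j^-p_j+\kappa_i^-p_i=tp_4+\kappa_j^+p_j+\kappa_i^+p_i.\tag{6}$$

Conversely, choose any of the four pairs $(j,i)$ and define $c$ by (6). We have $\kappa_j<0$ exactly when $t/s>\tau_i$, and $\kappa_i>0$ exactly when $t/s<\tau_j$. Since $\tau_j<1<\tau_i$, these cannot both hold. In the other three sign cases, (6) shows that $c$ is a positive multiple of $(1,\alpha)$ with $\alpha_3\le\alpha\le\alpha_4$. So $c$ is a positive combination of the other left and right vectors in exactly one way. This proves part 2.

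The formulas are continuous across $t/s=\tau_j$. As $s$ or $t$ tends to zero, the four solutions tend to the four ways of giving one left and one right index to each of the two labels not carried by $\ell$. These limits are the same from both sides of a ray of $Y$. Thus $\psi$ is continuous. It is equivariant because (5) has real coefficients.

Near $t/s=2/3$, only the two solutions with $j=1$ fail to be linear. Indeed, the four solutions with $z_3,z_4$ exchanged have ratio near $3/2$, which is not among the $\tau_j$. For $j=1$ we have $\kappa_i^-=(3t-2s)^+/\alpha_i$. Also
$$p_5=\tfrac25p_2+\tfrac35p_6,\qquad p_6=-\tfrac23p_2+\tfrac53p_5.$$
By (6), near this wall $8\psi$ is a linear map plus
$$\Big(\frac14\cdot\frac25-\frac16\cdot\frac23\Big)(3t-2s)^+\,\omega^R=-\frac1{90}(3t-2s)^+\,\omega^R .$$
Hence $\psi$ is not linear. ∎

#### Networks in general position

**Definition 2.7.** A **network of size $h$** is a formula of the following kind. For $j=1,\dots,h$ it forms a real linear combination $\ell_j$ of its variables and of $\psi(\ell_1),\dots,\psi(\ell_{j-1})$. We call the $\ell_j$ its **arguments**. Its outputs are real linear combinations of the variables and of all the $\psi(\ell_j)$.

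A **test network** is a network that defines a test map and whose first output involves only the variables.

A **cell** is a choice of a word $w$ and of sectors $S_1,\dots,S_h$. It contains those $\xi\in\sigma_w$ for which $\ell_j(\xi)\in\overline{S_j}$ for all $j$. We write $Z(F)$ for the number of cells that contain a zero of $F$. A test network is **clean** if, at each zero, no coordinate vanishes and no argument lies on a wall.

Networks are equivariant, positively homogeneous and Lipschitz. The points of a cell form a convex polytope on which the network is linear. For a clean network, every zero lies in exactly one cell. No cell contains two zeros, since the line through them would leave the cell at a zero that violates cleanness. So in this case $Z(F)$ is the number of zeros.

**Lemma 2.8.** *A sufficiently small change of the coefficients of a network does not increase $Z$. Every test network can be made clean by an arbitrarily small change.*

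*Proof.* A cell contains no zero exactly when $|F(\xi)|+\sum_j\operatorname{dist}(\ell_j(\xi),\overline{S_j})$ is positive on the compact set $\sigma_w$. This condition is open in the coefficients.

For the second statement, add a small real linear form in $\xi$ to every argument and every output. The coefficients of $F_0$ stay positive, so all zeros still carry three labels. Fix an open face with three labels and sectors $S_1,\dots,S_h$. Replace the $j$th use of $\psi$ by its linear formula on $S_j$.

For fixed $\xi$, the map from the added forms to $(\ell_1,\dots,\ell_h,F)$ is a submersion. By parametric transversality, for almost all added forms, the map $\xi\mapsto(\ell_1,\dots,\ell_h,F)$ is transverse to $\{F=0\}$ and to each subspace $\{F=0,\ \ell_j\in\Lambda\}$, where $\Lambda$ is the line spanned by a wall. These subspaces have codimensions $2d+2$ and $2d+3$. A facet has dimension $2d+2$, and all other faces have smaller dimension. There are finitely many choices of face and sectors, so the perturbed network is almost surely clean. ∎

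#### Approximation by networks

**Proposition 2.9.** *Let $F$ be a test map whose zero set $\mathcal Z$ is finite and consists of regular zeros. Then there is a clean test network of the same dimension with zero set $\mathcal Z$.*

For the proof, an **operator** is a network $H(\xi,\ell)$ with one additional variable $\ell\in\mathbb C$ and one output. We require that $H(\xi,0)=0$, and that no argument lies on a wall at the points $(\xi,0)$ with $\xi\in\mathcal Z$. Operators are closed under real linear combinations, composition in $\ell$, and the rescalings $H\mapsto R\,H(\xi,\ell/R)$ with $R>0$.

Let $\mathcal E$ be the algebra of continuous maps $\Theta:K\to\operatorname{End}_{\mathbb R}(\mathbb C)$ with $\Theta(\pi\xi)=\pi\Theta(\xi)\pi^{-1}$. The next lemma is an equivariant relative of the universal approximation theorem for neural networks, whose proof in [HSW] also uses the Stone–Weierstrass theorem.

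**Lemma 2.10.** *For every $\Theta\in\mathcal E$ and $\delta>0$ there is an operator $H$ with*
$$|H(\xi,\ell)-\Theta(\xi)\ell|\le\delta|\ell|\qquad\text{for all }\xi\in K,\ |\ell|\le1.$$

By rescaling, the bound $1$ on $|\ell|$ may be replaced by any constant.

*Proof.* The elements of $\mathcal E$ that can be approximated for every $\delta$ form a closed subalgebra $\mathcal A$ containing the identity.

*(a) Averages of derivatives lie in $\mathcal A$.* Let $\lambda$ be uniformly distributed in a ball of $\mathbb R^n$, and put $\Theta(\xi)=\mathbb E\,D\psi(\lambda\xi)$. For each $\xi_0\in K$, the point $\lambda\xi_0$ almost surely avoids the walls. So $\Theta$ is continuous, and it belongs to $\mathcal E$.

Moreover, $\xi_0$ has a neighborhood $W$ and a number $\kappa>0$ with the following property. With probability greater than $1-\delta$, the set $\lambda W$ lies in one sector at distance more than $\kappa$ from the walls. Cover $K$ by finitely many such $W$.

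By the law of large numbers there is a sample $\lambda_1,\dots,\lambda_M$ such that, for each $W$:

- more than $(1-\delta)M$ of the $\lambda_m$ have the property just stated;
- the mean of the matrices $D\psi(\lambda_m\xi_0)$ is within $\delta$ of $\Theta(\xi_0)$.

We may also assume that no $\lambda_m\xi$ with $\xi\in\mathcal Z$ lies on a wall. For large $R$ consider the operator
$$H(\xi,\ell)=\frac1M\sum_m\big(\psi(R\lambda_m\xi+\ell)-\psi(R\lambda_m\xi)\big).$$
On $W$, all but $\delta M$ of the summands equal $D\psi(\lambda_m\xi_0)\ell$, and the others are $O(|\ell|)$. So the error is $O(\delta)|\ell|$, with a constant depending only on $\psi$.

*(b) At each $\xi\in K$, the values of $\mathcal A$ fill $\operatorname{End}_{\mathbb R}(\mathbb C)$.* Using small balls in (a), we see that these values include the derivative of $\psi$ on every sector. Two $\mathbb C$-linear maps that agree on a wall are equal, and $\psi$ is not linear. So one of the derivatives is $\ell\mapsto\alpha\ell+\beta\bar\ell$ with $\beta\ne0$. By equivariance, $\omega\beta$ and $\omega^2\beta$ occur with the same $\alpha$. The differences span the antilinear maps, and products of antilinear maps give all $\mathbb C$-linear maps.

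*(c) $\mathcal A$ separates orbits.* Let $\xi,\xi'\in K$ lie in different orbits. We first show:
$$\text{there is a }\mu\in\mathbb R^n\text{ with }\mu\xi'=0\text{ and }\mu\xi\ne0.\tag{7}$$
Otherwise $\xi=S\xi'$ coordinatewise for an invertible $\mathbb R$-linear map $S$ of $\mathbb C$. Both points carry all three labels, so $S$ permutes the rays of $Y$. Since $1+\omega+\omega^2=0$, the map $S$ is a positive multiple of an element of $\mathfrak S_3$. Both points lie in $J_n$, so the multiple is $1$, a contradiction.

The derivative of $\psi$ jumps across some wall and across its two rotates. One of these three walls is not parallel to $\mu\xi$. So there are $\lambda\in\mathbb R^n$ and $s\in\mathbb R$ with $D\psi(\lambda\xi)\ne D\psi((\lambda+s\mu)\xi)$. Take the averages from (a) for a small ball around $\lambda$ and for its translate by $s\mu$. Their difference vanishes at $\xi'$ but not at $\xi$.

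By (b), the values at $\xi$ of the elements of $\mathcal A$ vanishing at $\xi'$ form a two-sided ideal of $\operatorname{End}_{\mathbb R}(\mathbb C)$. This ideal is nonzero, so it is the whole algebra.

*(d) Conclusion.* The square of a commutator of $2\times2$ matrices is scalar. By (c), the scalar-valued elements of $\mathcal A$ therefore separate the points of $K/\mathfrak S_3$. By Stone–Weierstrass, $\mathcal A$ contains all continuous invariant real functions.

By (b), any $\Theta\in\mathcal E$ agrees on any given orbit with an element of $\mathcal A$. Patching these elements with an invariant partition of unity approximates $\Theta$ uniformly. Hence $\mathcal A=\mathcal E$. ∎

*Proof of Proposition 2.9.* Write $F=(F_0,f)$. We first construct a network $\varphi$ that vanishes on $K$ exactly at $\mathcal Z$. If $\mathcal Z$ is empty, take $\varphi(\xi)=\xi$. Otherwise let $\xi^1,\dots,\xi^p$ represent the orbits in $\mathcal Z$.

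Near $(\xi^j,0)$, an operator is a linear function of $\ell$ alone. The resulting map from operators to $\operatorname{End}_{\mathbb R}(\mathbb C)^p$ is linear. Its image is dense by Lemma 2.10, so it is onto.

Choose an invariant partition of unity $\chi_1,\dots,\chi_p$ on $K$ with $\chi_i(\xi^i)=1$. Approximate $\chi_i\cdot\mathrm{id}$ by an operator. Correct its linear parts at the $\xi^j$ by a small combination of finitely many fixed operators, and rescale. This gives operators $H_i$ such that, for $|\ell|\le1$:

- $|H_i(\xi,\ell)-\chi_i(\xi)\ell|\le|\ell|/(2p)$ on $K$;
- near $\xi^j$, no argument lies on a wall, and $H_i(\xi,\ell)$ equals $\ell$ if $i=j$ and $0$ otherwise.

Let the components of $\varphi$ be the functions $H_i(\xi,\mu\xi)$. Here $\mu$ runs through a basis of $\{\mu:\mu\xi^i=0\}$, scaled so that $|\mu\xi|\le1$ on $K$. Then $\varphi$ vanishes on $\mathcal Z$. At any other point of $K$ some $\chi_i$ is at least $1/p$, so $\varphi\neq0$ there by (7).

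Near $\xi^i$ the map $\varphi$ is linear. A vector in its kernel has the form $S\xi^i$ with $S\in\operatorname{End}_{\mathbb R}(\mathbb C)$. If this vector lies in the span of the facet of $\xi^i$, then $S$ preserves three distinct lines and is therefore scalar. So on that span the kernel is $\mathbb R\xi^i$. Since $f$ is linear near $\xi^i$ and vanishes at $\xi^i$, we have $f=\Theta_i\varphi$ there for a constant $\mathbb R$-linear map $\Theta_i$. We transport $\Theta_i$ around the orbit.

Away from $\mathcal Z$, the map $\eta\mapsto f\,\langle\varphi,\eta\rangle/|\varphi|^2$, formed with the real inner product, sends $\varphi$ to $f$. Patching with invariant cutoff functions gives
$$f(\xi)=\Theta(\xi)\varphi(\xi)\quad\text{on }K,$$
where $\Theta$ is a matrix with entries in $\mathcal E$. Regularity of the zeros and compactness also give $|f|\ge c|\varphi|$ on $K$ for some $c>0$.

Now replace each entry of $\Theta$ by an operator from Lemma 2.10. For small $\delta$ we obtain a network $\tilde f$ with
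$$|\tilde f-f|\le\tfrac c2|\varphi|\le\tfrac12|f|\quad\text{on }K.$$
Thus $(F_0,\tilde f)$ has zero set $\mathcal Z$. At these zeros the arguments of $\varphi$ avoid the walls, and the remaining operators are evaluated at $\ell=0$. So the network is clean. ∎

### 2.4 Step 4: Reduction to linear maps

For a test network $F$ of dimension $d$, put
$$\nu(F)=\frac{Z(F)}{6\cdot2^d}.$$

**Proposition 2.11.** *Let $F$ be a test network of size $h\ge1$, and let $\varepsilon>0$. There is a test network $F'$ of size $h-1$ and larger dimension with $\nu(F')<\nu(F)+\varepsilon$.*

*Proof.* By Lemma 2.8 we may assume that $F$ is clean. Isolate its first argument by writing
$$F(\xi)=G\big(\xi,\psi(\lambda\xi)\big),$$
where $\lambda\in\mathbb R^n$ and $G$ is a network of size $h-1$. Fix a small $\delta>0$, and then let $M$ be large. Constants in the $O$-notation depend only on $F$.

Choose $\lambda_1,\dots,\lambda_M$ generically within distance $\delta$ of $\lambda$. The faces of $J_n$ have dimension less than $n$. So, by transversality as in Lemma 2.8, for each $\xi\in K$ fewer than $n$ of the points $\lambda_m\xi$ lie on walls.

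Introduce new variables $z^1,\dots,z^M\in Y^6$. Let $F'$ be the network whose vanishing expresses the following equations:

- $G(\xi,\eta)=0$, where $\eta=\frac1M\sum_mz^m_2$;
- for each $m$, the vector $z^m$ solves (5) with $\ell=\lambda_m\xi$.

It has size $h-1$, with $6M$ more variables and $3M$ more outputs than $F$. We show that
$$Z(F')\le\big(Z(F)+o(1)\big)\,8^M\qquad(M\to\infty).\tag{8}$$

By Lemma 2.6(1), a zero of $F'$ has $\xi\neq0$. We rescale it so that $\xi\in K$. The same lemma and compactness then show that all $z^m$ are $O(1)$.

The **pattern** of $\xi$ records a facet containing $\xi$ and, for each $m$, either the sector containing $\lambda_m\xi$ or the fact that $\lambda_m\xi$ lies on a wall. On each facet the pattern is determined by the position of $\xi$ in an arrangement of $O(M)$ hyperplanes. So there are $O(M^n)$ patterns.

Number the eight solutions of (5) on each sector. A **selection** is an element of $\{1,\dots,8\}^M$. Together with a pattern, it specifies $z^m$ as a linear function of $\xi$ for each $m$ that is not on a wall. It also specifies the word of $z^m$, by Lemma 2.6(2). Only the words of fewer than $n$ further vectors $z^m$, and the $h-1$ sectors for $G$, remain open. Thus a pattern and a selection account for $O(1)$ cells of $F'$.

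Fix a pattern and choose the selection uniformly at random. For the indices $m$ not on walls, the differences
$$z_2^m-\psi(\lambda_m\xi),$$
computed with the formulas of the prescribed sectors, are independent random linear functions of $\xi$. They have mean zero and bounded coefficients. Call the selection **typical** for the pattern if their sum has modulus at most $\delta M$ on the whole facet.

Hoeffding's inequality [Ho] says that a sum of at most $M$ independent real variables, each of mean zero and bounded by $C$, exceeds $\delta M$ in modulus with probability at most $2e^{-\delta^2M/(2C^2)}$. Apply it to the real and imaginary parts at the $n$ vertices of the facet. A selection is then atypical with probability $O(e^{-cM})$, where $c>0$ depends on $F$ and $\delta$. The atypical selections therefore account for
$$O(M^ne^{-cM})\,8^M=o(8^M)$$
cells in total.

Now consider a zero with a typical selection. The indices on walls contribute $O(1/M)$ to $\eta$, and $\psi$ is Lipschitz. Hence
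$$|\eta-\psi(\lambda\xi)|=O(\delta+1/M).$$
Since $G(\xi,\eta)=0$, we get $|F(\xi)|=O(\delta+1/M)$. For small $\delta$ and large $M$, compactness of $K$ puts $\xi$ as close as we wish to a zero $\xi^*$ of $F$. Because $F$ is clean:

- $\xi$ is interior to the facet of $\xi^*$;
- every $\lambda_m\xi$ lies in the sector of $\lambda\xi^*$;
- every argument of $G$ at $(\xi,\eta)$ lies in the same sector as at $(\xi^*,\psi(\lambda\xi^*))$.

So the cell of this zero is determined by $\xi^*$ and the selection. This gives at most $Z(F)\,8^M$ cells and proves (8).

Finally, give the new variables small positive coefficients in the first output. By Lemma 2.8 this does not increase $Z$, and it makes $F'$ a test network of dimension $d+3M$. By (8), $\nu(F')\le\nu(F)+o(1)$. ∎

*Proof of Theorem 2.1.* Propositions 2.5 and 2.9 give a test network with $\nu<\varepsilon$. Apply Proposition 2.11 repeatedly, with errors small enough to keep $\nu<\varepsilon$, until the size is zero. The result is a real matrix with positive first row. By Lemma 1.6, it describes $2d+3$ points in some $\mathbb R^d$ with fewer than $\varepsilon\,2^d$ Tverberg partitions. ∎

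## 3 Tverberg partitions and winding partitions in high dimensions

One counterexample gives counterexamples in all higher dimensions.

**Lemma 3.1.** *For all $d,d'\ge0$ we have $T(d+d'+1)\le2\,T(d)\,T(d')$.*

*Proof.* By Lemmas 1.6 and 2.8 there are clean linear test maps $F$ and $F'$ with $6T(d)$ and $6T(d')$ zeros. Identify their first variables, and consider
$$\big(F(\xi_1,\xi),\ F'(\xi_1,\xi')\big).$$
After adding $F'_0$ to $F_0$, this is a linear test map of dimension $d+d'+1$. By cleanness, every zero has $\xi_1\ne0$. For each of the three labels of $\xi_1$ there are $2T(d)\cdot2T(d')$ zeros, each interior to a facet. Lemma 1.6 gives the bound. ∎

*Proof of Theorem 1.4.* Put $\theta(k)=T(k-1)/2^{k-1}$ for $k\geq 1$. Lemma 3.1 says that $\theta(k+k')\le\theta(k)\theta(k')$. By Fekete's lemma, $\theta(k)^{1/k}$ converges to its infimum. This infimum is less than $1$ by Theorem 2.1. So $\gamma$ exists and $\gamma<2$. Theorem 1.3 gives $\gamma\ge3/2$. ∎

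We recall the definition from [Sch]. Let $f$ map the $(d-1)$-skeleton of the simplex $\Delta^{2d+2}$ continuously to $\mathbb R^d$. Three disjoint faces of dimension at most $d$ form a **winding partition** if some point $p$ has the following two properties:

- it lies in the image of each of the faces of dimension less than $d$;
- for each of the $d$-faces, the image of the boundary contains $p$ or has nonzero winding number around $p$.

**Corollary 3.2.** *There is a constant $c<2$ such that, for all large $d$, some linear map $\Delta^{2d+2}\to\mathbb R^d$ has at most $c^d$ sets of three disjoint faces with intersecting images. Its restriction to the $(d-1)$-skeleton has at most $c^d$ winding partitions. Hence all three forms of Sierksma's conjecture in* [Sch, Section 2.3] *are false for $q=3$.*

*Proof.* Take $\gamma<c<2$ and a clean configuration attaining $T(d)$. Any three disjoint faces with intersecting images use all the vertices, so they form one of its Tverberg partitions. If the boundary of a $d$-face has nonzero winding number around $p$, then the image of the face contains $p$. So every winding partition is a Tverberg partition as well. ∎

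**Remark 3.3.** Step 1 relies on the fact that, with three labels, a sum of two distinct generators of $V$ is again a single term. The proof therefore makes no claim about $q\ge4$. It also leaves open the value of $\gamma$ and the least dimension of a counterexample.
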